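\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Th}{\mathcal T_h}
\newcommand{\Nh}{\mathcal N_h^0}
\newcommand{\Eh}{\mathcal E_h^0}
\newcommand{\Kh}{\mathcal K_h}

\title[Linear FEM for the Monge--Amp\`ere Equation]{Linear Finite Elements of Optimal Order for the Monge--Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{BGM}, thin plates were discretized with continuous finite elements and a discrete Hessian that lifts the jumps of the gradient. We apply the lowest-order form of this Hessian to the Monge--Amp\`ere equation in the plane, and show that piecewise linear elements then converge with optimal order on unstructured meshes. The method has the nearest-neighbor stencil and no parameter. On every triangulation it has a unique solution, which an iteration with a fixed matrix finds from any initial guess. For every $H^2$ solution, the error in the energy norm of the linearized operator is at most the interpolation error. For smooth uniformly convex solutions and quasi-uniform meshes, we prove the orders $h$ in $W^{1,\infty}$, $h^2$ in $L^2$ and $h^2|\log h|$ in $L^\infty$. We also obtain an algebraic rate when the right-hand side is an arbitrary finite measure.
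\end{abstract}

\maketitle

\section{Introduction}

Equations of Monge--Amp\`ere type describe surfaces of prescribed Gauss curvature, reflectors and optimal transport maps; see the survey \cite{NSZ}. The model problem on a convex domain $\Omega\subset\R^2$ is to find a convex function $u$ such that
\begin{equation}\label{eq:MA}
\det D^2u=\mu\quad\text{in }\Omega,\qquad u=g\quad\text{on }\partial\Omega .
\end{equation}

Error estimates for \eqref{eq:MA} are known for $C^1$ elements \cite{Bohmer}, for $C^0$ penalty methods \cite{BGNS,Neilan13}, and for methods with a discrete Hessian \cite{Awanou14,Neilan14}; see also \cite{LP}. These analyses treat the discrete problem as a perturbation of its linearization. They require polynomials of degree at least two, a smooth uniformly convex solution and a sufficiently fine mesh, and they give local uniqueness. Lowest-order variants have been tried, but are not covered by this theory; see the discussion in \cite{Awanou14}. There are two obstacles. On a general mesh, the discrete second derivatives of a linear interpolant have errors of order one, so the nonlinearity is not a small perturbation. Moreover, convex piecewise linear functions on a given family of meshes need not be dense among convex functions \cite{CLM}.

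Methods with linear elements therefore change the mesh, the stencil or the equation. The Oliker--Prussner method \cite{OP} uses the mesh induced by a convex envelope, and its pointwise rates \cite{NZ} assume a translation invariant set of nodes. The two-scale method \cite{NNZ} works on unstructured meshes, but it has a wide stencil and its proven order is at most one. The recent recovery-based method \cite{CGZ} is analyzed for a regularized equation. We refer to \cite{Peruso} for a least-squares splitting scheme, and to \cite{Awanou13,GT} for approximations of nonsmooth solutions that regularize the data or the operator. To our knowledge, it has remained open whether linear elements, on a given unstructured mesh and with their usual stencil, can solve \eqref{eq:MA} as accurately as they solve the Poisson problem.

We show that they can. Our starting point is the method of Bonito, Guignard and Morvant \cite{BGM} for the stretching and bending of plates. It uses continuous elements and replaces the Hessian by a discrete Hessian $H_h$, taken from \cite{BGNY}, which lifts the jumps of the gradient into the elements. We take $H_h$ for linear elements and insert it in the identity $2\det D^2u=\dv(\cof D^2u\,\nabla u)$. We thus seek a continuous piecewise linear $u_h$, equal to $g$ at the boundary nodes, such that
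\begin{equation}\label{eq:intro}
\int_{\Omega_h}\cof H_h(u_h)\nabla u_h\cdot\nabla w=-2\int_{\Omega_h} w\dd\mu
\end{equation}
for all piecewise linear $w$ that vanish on the boundary. Convexity is replaced by one linear inequality per interior node: the jumps of the normal derivative across the edges at that node must have a nonnegative sum.

\subsection{Contributions}
First, the discrete problem has exactly one solution on every triangulation of a convex polygon (Theorem~\ref{thm:wp}). Second, if $u\in H^2$, then
\[
\|u-u_h\|_u\le\|u-I_hu\|_u,\qquad\text{where}\quad \|v\|_u^2:=\int_{\Omega_h}\cof D^2u\,\nabla v\cdot\nabla v
\]
and $I_h$ is the nodal interpolant (Theorem~\ref{thm:energy}). This requires no condition on the size or shape of the triangles, and the equation may degenerate. Third, for smooth uniformly convex solutions we recover the classical $L^2$, $L^\infty$ and $W^{1,\infty}$ estimates for linear elements (Theorem~\ref{thm:optimal}). Finally, the same method converges uniformly with an algebraic rate when $\mu$ is any finite measure and $g$ is convex and Lipschitz (Theorem~\ref{thm:rough}).

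The analysis in \cite{BGM} rests on the convergence of $H_h$ and on the coercivity provided by a stabilization term. Here the convergence of $H_h$ becomes an exact identity when it is tested with the tensors $\nabla v\otimes\nabla w$ (Lemma~\ref{lem:exact}). Stabilization is not needed, because the linearized discrete operator is positive on a cone much larger than that of convex functions (Theorem~\ref{thm:pos}). This inequality, of Alexandrov--Fenchel type, is the main new ingredient. The results are limited to two dimensions, and we report no numerical experiments.

\subsection{Outline}
Section~\ref{sec:problem} collects facts on \eqref{eq:MA}. Section~\ref{sec:fem} defines the method and establishes its stability. The error estimates are stated and proved in Section~\ref{sec:conv}. Section~\ref{sec:iter} treats the iterative solver, and Section~\ref{sec:example} contains an example that can be solved by hand.

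\subsection{Notation}
The disc of center $x$ and radius $r$ is $B_r(x)$, and $p^\perp:=(-p_2,p_1)$. The cofactor of a symmetric $2\times2$ matrix $M$ satisfies $\cof M\,p\cdot q=Mp^\perp\cdot q^\perp$. We fix a smooth mollifier $\eta\geq0$ supported in $B_1(0)$ and set $\eta_\rho:=\rho^{-2}\eta(\cdot/\rho)$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $h$ and of the auxiliary parameters in the proofs.

\section{The Dirichlet Problem}\label{sec:problem}

\subsection{Problem Setting and Preliminaries}
Let $\Omega\subset\R^2$ be bounded, open and convex, with diameter $R$, and set $d(x):=\operatorname{dist}(x,\partial\Omega)$. Let $\mu\ge0$ be a finite Borel measure on $\Omega$ and let $g\in C(\overline\Omega)$ be convex. The Monge--Amp\`ere measure of a convex function $v$ is $Mv(E):=|\partial v(E)|$. It equals $\det D^2v\dd x$ if $v\in H^2$. There is a unique convex $u\in C(\overline\Omega)$ with $Mu=\mu$ in $\Omega$ and $u=g$ on $\partial\Omega$ \cite[Theorem 1.1]{Hartenstine}, called the Aleksandrov solution of \eqref{eq:MA}.

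We use the following facts about convex $v,w\in C(\overline\Omega)$; see \cite[Chapter 2]{Figalli}.
\begin{itemize}
\item[(F1)] $M(v+w)\ge Mv+Mw$. If $Mv\ge Mw$ in an open set $\omega\subset\Omega$ and $v\le w$ on $\partial\omega$, then $v\le w$ in $\omega$.
\item[(F2)] If $w=0$ on $\partial\Omega$, then $w(x)^2\le CR\,d(x)\,Mw(\Omega)$.
\item[(F3)] Locally uniform convergence of convex functions implies weak convergence of their Monge--Amp\`ere measures.
\end{itemize}

\subsection{Lipschitz Approximation}
The next lemma is needed only for Theorem~\ref{thm:rough}.

\begin{lemma}[Truncation of the measure]\label{lem:trunc}
Assume that $g$ is Lipschitz. For $0<\rho\le1$, let $\mu^\rho$ be the restriction of $\mu$ to $\{d\ge\rho\}$ and let $u^\rho$ be the solution with data $(\mu^\rho,g)$. Then $0\le u^\rho-u\lesssim\rho^{1/2}$ and $\operatorname{Lip}u^\rho\lesssim\rho^{-1/2}$.
\end{lemma}

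\begin{proof}
Let $w_1$ and $w_2$ be the solutions with data $(\mu-\mu^\rho,0)$ and $(\mu^\rho,0)$. By (F2), $w_1\ge-C\rho^{1/2}$ on $\{d\le\rho\}$. Comparison with a constant extends this bound to $\{d>\rho\}$, where $Mw_1=0$. Since $u^\rho+w_1\le u\le u^\rho$ by (F1), the first claim follows.

Likewise, $w_2\ge-C\rho^{-1/2}d$ on $\{d\ge\rho\}$. Comparison with the convex function $-C\rho^{-1/2}d$ extends this to $\{d<\rho\}$. Hence $u^\rho\ge g+w_2\ge g-C\rho^{-1/2}d$. Let $0\neq p\in\partial u^\rho(x)$, and let $y\in\partial\Omega$ lie on the ray from $x$ in the direction $p$. Then
\[
|p|\,|y-x|\le g(y)-u^\rho(x)\le(\operatorname{Lip}g+C\rho^{-1/2})|y-x|. \qedhere
\]
\end{proof}

\section{Finite Element Discretization}\label{sec:fem}

Let $\Th$ be a conforming triangulation of an open convex polygon $\Omega_h$ whose boundary nodes lie on $\partial\Omega$, so that $\Omega_h\subset\Omega$. Let $h$ be the largest diameter of its triangles. The set $\Nh$ of interior nodes is assumed to be nonempty, and $\Eh$ is the set of edges not contained in $\partial\Omega_h$. We write $y\sim z$ if $[z,y]$ is an edge.

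Let $S_h$ be the space of continuous piecewise affine functions, with nodal basis $\{\varphi_z\}$ and interpolant $I_h$. Its subspace $S_h^0$ consists of the functions that vanish on $\partial\Omega_h$; these are extended by zero to $\R^2$. Norms without a domain are taken over $\Omega_h$. For $U\in H^2(\Omega_h)$ we set
\[
(v,w)_U:=\int_{\Omega_h}\cof D^2U\,\nabla v\cdot\nabla w .
\]
If $U$ is convex, this form is positive semidefinite and we write $\|v\|_U^2:=(v,v)_U$. Cofactors of Hessians are divergence free, so by density of smooth functions in $H^2$,
\begin{equation}\label{eq:weak}
(U,w)_U=-2\int_{\Omega_h}w\det D^2U\qquad\forall w\in S_h^0 .
\end{equation}

\subsection{Discrete Hessian}
Let $e\in\Eh$ have unit normal $n_e$ pointing from the triangle $T^-$ to the triangle $T^+$. For $\phi\in S_h$, set $j_e(\phi):=(\nabla\phi|_{T^+}-\nabla\phi|_{T^-})\cdot n_e$. This does not depend on the orientation of $n_e$. The broken Hessian of $\phi$ vanishes, so the discrete Hessian of \cite[Section 3.2]{BGM}, with piecewise constant liftings, reduces to
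\[
H_h(\phi)|_T=\frac1{2|T|}\sum_{e\in\Eh,\ e\subset\partial T}|e|\,j_e(\phi)\,n_e\otimes n_e .
\]
The tangential derivative $\partial_tv$ of $v\in S_h$ is single valued on each edge. Therefore
\begin{equation}\label{eq:ah}
a_h(\phi;v,w):=\int_{\Omega_h}\cof H_h(\phi)\nabla v\cdot\nabla w=\sum_{e\in\Eh}j_e(\phi)\int_e\partial_tv\,\partial_tw
\end{equation}
for $\phi,v,w\in S_h$. The following identity is a form of the commuting property of the Hellan--Herrmann--Johnson element \cite{BOP}.

\begin{lemma}[Exact consistency of $H_h$]\label{lem:exact}
For $U\in H^2(\Omega_h)$, $v\in S_h$ and $w\in S_h^0$, we have $a_h(I_hU;v,w)=(v,w)_U$.
\end{lemma}

\begin{proof}
Let $E:=U-I_hU$. On a triangle $T$ with outer normal $n$, the vectors $p:=(\nabla v)^\perp$ and $q:=(\nabla w)^\perp$ are constant. Since $\int_e\partial_tE=0$ on each edge,
\[
\int_T\cof D^2U\,\nabla v\cdot\nabla w=\int_{\partial T}(q\cdot n)(p\cdot\nabla E)=\int_{\partial T}\partial_nE\;\partial_tv\,\partial_tw .
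\]
Now sum over $T$. On boundary edges $\partial_tw=0$. On an interior edge $e$, the two outer normal derivatives of $E$ add up to $j_e(I_hU)$.
\end{proof}

We next localize $a_h$ at the nodes. For $z\in\Nh$ and $v\in S_h$, let $v^z(\vartheta)$ be the one-sided derivative of $v$ at $z$ in the direction $(\cos\vartheta,\sin\vartheta)$. Define
\[
A_z(\phi,v):=\frac12\int_0^{2\pi}\big(\phi^zv^z-(\phi^z)'(v^z)'\big)\dd\vartheta,\qquad \ell_z(v):=\int_0^{2\pi}v^z\dd\vartheta,
\]
and $A_z(v):=A_z(v,v)$. If $v$ is convex near $z$, then $v^z$ is the support function of the polygon $\partial v(z)$, which has area $A_z(v)$ and perimeter $\ell_z(v)$. In general, $A_z$ is the classical mixed area of polygons with signed side lengths, whose Lorentzian signature is well known \cite{BG,Schneider}.

\begin{lemma}[Nodal representation]\label{lem:nodal}
Let $\phi,v\in S_h$, $w\in S_h^0$ and $z\in\Nh$. Then
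\begin{gather}
A_z(\phi,v)=\frac12\sum_{e=[z,y]}\frac{j_e(\phi)}{|e|}\big(v(y)-v(z)\big),\label{eq:Az}\\
\ell_z(v)=\sum_{e\ni z}j_e(v)=\sum_{y\sim z}m_{zy}\big(v(y)-v(z)\big),\label{eq:lz}\\
a_h(\phi;v,w)=-2\sum_{y\in\Nh}w(y)A_y(\phi,v)=a_h(v;\phi,w),\label{eq:sym}
\end{gather}
with weights $m_{zy}>0$ that depend only on the mesh. Moreover, there is a positive semidefinite symmetric bilinear form $\langle\cdot,\cdot\rangle_z$, with seminorm $q_z$, such that
\begin{equation}\label{eq:lorentz}
4\pi A_z(\phi,v)=\ell_z(\phi)\ell_z(v)-\langle\phi,v\rangle_z .
\end{equation}
\end{lemma}

\begin{proof}
In the sense of distributions, $(\phi^z)''+\phi^z=\sum_{e\ni z}j_e(\phi)\delta_{\vartheta_e}$, where $\vartheta_e$ is the direction of $e$. Testing with $v^z$ gives \eqref{eq:Az}, and testing with $1$ gives the first equality in \eqref{eq:lz}. Integrating $v^z$ over each sector gives the second, with
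\[
m_{zy}=\frac{\tan(\alpha/2)+\tan(\alpha'/2)}{|y-z|},
\]
where $\alpha,\alpha'$ are the two angles at $z$ adjacent to $[z,y]$. These are Floater's mean value weights \cite{FloaterMV}.

Multiplying \eqref{eq:Az} by $w(z)$ and collecting the two contributions of each edge gives the first equality in \eqref{eq:sym}. The second follows from the symmetry of $A_y$. Finally, Parseval's identity gives \eqref{eq:lorentz} with $\langle\phi,v\rangle_z=4\pi^2\sum_{|k|\ge2}(k^2-1)\hat\phi_k\overline{\hat v_k}$, where $\hat\phi_k,\hat v_k$ are the Fourier coefficients of $\phi^z,v^z$.
\end{proof}

Since $a_h$ is also symmetric in its last two arguments, \eqref{eq:sym} implies
\begin{equation}\label{eq:swap}
a_h(v;v,w)=a_h(w;v,v)\qquad\forall v,w\in S_h^0 .
\end{equation}

\subsection{Discrete Miranda--Talenti and Aleksandrov Inequalities}
Lemmas~\ref{lem:exact} and~\ref{lem:nodal} hold for any triangulated polygon. In the next two proofs we extend $\Th$ to a triangulation of a polygon $\widetilde\Omega$ that contains $\overline{\Omega_h}$ in its interior. The form \eqref{eq:ah} on that mesh is denoted by $\tilde a$.

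\begin{lemma}[Weighted Miranda--Talenti inequality]\label{lem:MT}
If $U\in C^2(\R^2)$ and $U\le0$ on $\partial\Omega_h$, then
\begin{equation}\label{eq:MTw}
(v,v)_U\le-2\sum_{z\in\Nh}U(z)A_z(v)\qquad\forall v\in S_h^0 .
\end{equation}
In particular, fix $x_0\in\Omega$ and set $\beta_z:=2R^2-|z-x_0|^2\in[R^2,2R^2]$. Then
\begin{equation}\label{eq:MT}
\|\nabla v\|_{L^2}^2\le\sum_{z\in\Nh}\beta_zA_z(v)\qquad\forall v\in S_h^0 .
\end{equation}
\end{lemma}

\begin{proof}
After a cutoff outside $\overline{\Omega_h}$, we may assume that $U=0$ on $\partial\widetilde\Omega$. Lemma~\ref{lem:exact}, \eqref{eq:swap} and \eqref{eq:sym} on the larger mesh give
\[
(v,v)_U=\tilde a(I_hU;v,v)=\tilde a(v;v,I_hU)=-2\sum_{z\in\overline{\Omega_h}}U(z)A_z(v),
\]
where the sum runs over nodes. Let $z\in\partial\Omega_h$. Since $\Omega_h$ is convex, $v^z$ vanishes outside an interval of length at most $\pi$. Wirtinger's inequality then gives $A_z(v)\le0$. Thus the boundary terms are nonpositive, which proves \eqref{eq:MTw}. The choice $U=|x-x_0|^2-2R^2$ gives \eqref{eq:MT}.
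\end{proof}

\begin{lemma}[Aleksandrov inequality without convexity]\label{lem:ABP}
For every $v\in S_h$, there is a concave $1$-Lipschitz function $\psi$ on $\overline{\Omega_h}$, vanishing on $\partial\Omega_h$, such that
\[
\big(\|v\|_{L^\infty}-\|v\|_{L^\infty(\partial\Omega_h)}\big)^2\le R\sum_{z\in\Nh}\psi(z)A_z(v)+\frac R2\|\partial_tv\|_{L^2(\partial\Omega_h)}^2 .
\]
\end{lemma}

\begin{proof}
Let $z_0$ maximize $|v|$ over $\Nh$. Let $\psi$ be the cone with $\psi(z_0)=\operatorname{dist}(z_0,\partial\Omega_h)$ and $\psi=0$ on $\partial\Omega_h$. Its gradient jumps by some length $J_k$ across the segment $\sigma_k$ from $z_0$ to the $k$th corner of $\Omega_h$. We have $|\nabla\psi|\le1$, and $\nabla\psi$ takes a value $p$ with $|p|=1$. As $\psi$ is maximal at $z_0$, the gradient also takes a value $p'$ with $p'\cdot p\le0$. Going once around $z_0$, we find $\sum_kJ_k\ge2|p-p'|\ge2$.

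Extend $\psi$ by zero, and extend $v$ to a finite element function that vanishes on $\partial\widetilde\Omega$. Refine the mesh so that $\psi$ is also piecewise affine. This leaves $A_z(v)$ unchanged at the old nodes. Near a new node, $v$ is affine or has a single straight crease, so $A_z(v)=0$ there. On the refined mesh, \eqref{eq:sym} and \eqref{eq:swap} give
\[
-2\sum_{z\in\Nh}\psi(z)A_z(v)=\tilde a(\psi;v,v)=\int_{\partial\Omega_h}|\nabla\psi|(\partial_tv)^2-\sum_kJ_k\int_{\sigma_k}(\partial_tv)^2 .
\]
By the Cauchy--Schwarz inequality, each integral over $\sigma_k$ is at least $R^{-1}(\|v\|_{L^\infty}-\|v\|_{L^\infty(\partial\Omega_h)})^2$. The claim follows.
\end{proof}

\subsection{Discrete Problem}
We seek $u_h\in S_h$, equal to $g$ at the boundary nodes, such that
\begin{equation}\label{eq:scheme}
a_h(u_h;u_h,w)=-2\int_{\Omega_h}w\dd\mu\quad\forall w\in S_h^0,\qquad \ell_z(u_h)\ge0\quad\forall z\in\Nh .
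\end{equation}
Set $\mu_z:=\int\varphi_z\dd\mu$. By \eqref{eq:sym}, the equation says that $A_z(u_h)=\mu_z$ for all $z\in\Nh$. By \eqref{eq:lorentz}, the whole of \eqref{eq:scheme} is equivalent to
\begin{equation}\label{eq:fixed}
\ell_z(u_h)=\big(4\pi\mu_z+q_z(u_h)^2\big)^{1/2}\qquad\forall z\in\Nh .
\end{equation}
In particular, $u_h$ belongs to the convex cone
\[
\Kh:=\{\phi\in S_h\ |\ \ell_z(\phi)\ge q_z(\phi)\ \ \forall z\in\Nh\}.
\]

\begin{thm}[Well-posedness and stability]\label{thm:wp}
For every finite measure $\mu\ge0$ and arbitrary values at the boundary nodes, \eqref{eq:scheme} has a unique solution. Let $v$ be the difference of two solutions, with measures $\mu$ and $\tilde\mu$. Then $A_z(v)\le|\mu_z-\tilde\mu_z|$ for all $z\in\Nh$, and
\begin{equation}\label{eq:stab}
\|v\|_{L^\infty}\le\|v\|_{L^\infty(\partial\Omega_h)}+R^{1/2}\Big(\int_\Omega d\dd|\mu-\tilde\mu|+\|\partial_tv\|^2_{L^2(\partial\Omega_h)}\Big)^{1/2}.
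\end{equation}
\end{thm}

\begin{proof}
Existence and uniqueness follow from Proposition~\ref{prop:iter} below, whose proof uses only \eqref{eq:lorentz} and \eqref{eq:MT}. For $\phi_1,\phi_2\in\Kh$, \eqref{eq:lorentz} gives
\[
4\pi A_z(\phi_1,\phi_2)\ge\ell_z(\phi_1)\ell_z(\phi_2)-q_z(\phi_1)q_z(\phi_2)\ge4\pi\big(A_z(\phi_1)A_z(\phi_2)\big)^{1/2}.
\]
Hence $A_z(v)\le(\mu_z^{1/2}-\tilde\mu_z^{1/2})^2\le|\mu_z-\tilde\mu_z|$. The function $\psi$ of Lemma~\ref{lem:ABP} satisfies $0\le I_h\psi\le\psi\le d$ on $\Omega_h$, and \eqref{eq:stab} follows.
\end{proof}

The weights $j_e(\phi)$ in \eqref{eq:ah} can be negative when $\phi\in\Kh$. Nevertheless, the form they define is nonnegative. We prove this by following its signature along a deformation, as in Hilbert's and Alexandrov's proofs of the inequalities for mixed volumes \cite{Schneider}. Here the mesh itself is deformed, by the morphing procedure of \cite{FG}.

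We need the following result of Floater \cite[Theorem 4.1]{Floater}. Let $\Psi$ be a continuous piecewise affine map on a triangulated, simply connected polygon that maps the boundary homeomorphically onto the boundary of a convex polygon $P$. Suppose that the image of each interior node is a convex combination, with positive weights, of the images of all its neighbors. Then $\Psi$ is one-to-one, provided that no interior edge joining two boundary nodes is mapped into $\partial P$.

\begin{thm}[Positivity of the linearization]\label{thm:pos}
For all $\phi\in\Kh$ and $v\in S_h^0$, we have $a_h(\phi;v,v)\ge0$.
\end{thm}

\begin{proof}
Let $\Kh^\circ$ be the open convex cone on which $\ell_z>q_z$ for all $z\in\Nh$. It contains the solution of \eqref{eq:scheme} with $\mu=\sum_{z\in\Nh}\delta_z$, so it is nonempty and its closure is $\Kh$. It is enough to consider $\phi\in\Kh^\circ$.

\smallskip\noindent
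{\em Step 1: Nondegeneracy.} Let $\phi\in\Kh^\circ$, and let $v\in S_h^0$ satisfy $a_h(\phi;v,w)=0$ for all $w\in S_h^0$. Then $A_z(\phi,v)=0$ for all $z\in\Nh$. By \eqref{eq:lorentz}, $\ell_z(\phi)|\ell_z(v)|\le q_z(\phi)q_z(v)$. Hence $|\ell_z(v)|\le q_z(v)$, that is, $A_z(v)\le0$. Now \eqref{eq:MT} gives $v=0$.

The symmetric form $a_h(\phi;\cdot,\cdot)$ on $S_h^0$ is therefore nondegenerate. Its number of negative eigenvalues is then constant on the connected set $\Kh^\circ$, and we call this number $\iota(\Th)$.

\smallskip\noindent
{\em Step 2: Deformation of the mesh.} For $s\in[0,1]$, keep the boundary nodes fixed and move the interior nodes to the positions $z^s$ determined by
\[
\sum_{y\sim z}\big((1-s)m_{zy}+s\big)(y^s-z^s)=0\qquad\forall z\in\Nh .
\]
The weights are positive, so by the maximum principle this system has a unique solution, which is continuous in $s$. Since $\ell_z$ vanishes on affine functions, \eqref{eq:lz} gives $z^0=z$. Interior edges joining two boundary nodes do not move. By Floater's theorem, the nodes $z^s$ therefore define a triangulation $\Th^s$ of $\Omega_h$ with the same connectivity. Step 1 applies to each $\Th^s$.

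Fix $s_0$ and the nodal values of a function in $\Kh^\circ$ on $\Th^{s_0}$. The quantities $\ell_z$, $q_z$ and the matrix of $a_h(\phi;\cdot,\cdot)$ depend continuously on the positions of the nodes. For $s$ near $s_0$, the same nodal values thus define a function in $\Kh^\circ$ on $\Th^s$, and the matrix keeps its signature. Hence $\iota(\Th^s)$ is locally constant, and $\iota(\Th)=\iota(\Th^1)$.

\smallskip\noindent
{\em Step 3: The final mesh.} On $\Th^1$ we have $\sum_{y\sim z}(y-z)=0$ at every interior node. We use the Maxwell--Cremona lifting. Prescribe the jump $|e|n_e$ across each interior edge $e$. These jumps sum to zero around each interior node, and $\Omega_h$ is simply connected, so they are the jumps of a piecewise constant vector field. They are normal to the edges, so this field is the gradient of some $\phi^*\in S_h$ with $j_e(\phi^*)=|e|$.

The function $\phi^*$ is convex and each $\partial\phi^*(z)$, $z\in\Nh$, is a nondegenerate polygon. Thus $\phi^*\in\Kh^\circ$. Finally, $a_h(\phi^*;v,v)=\sum_{[y,z]\in\Eh}(v(y)-v(z))^2\geq0$, so $\iota(\Th^1)=0$.
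\end{proof}

\section{Convergence of the Discrete Solutions}\label{sec:conv}

We first state the error estimates. Throughout, $u$ is the Aleksandrov solution of \eqref{eq:MA} and $u_h$ solves \eqref{eq:scheme}.

\begin{thm}[Energy estimate]\label{thm:energy}
If $u\in H^2(\Omega_h)$, then on every triangulation
\[
\|u-u_h\|_u^2+\|u_h-I_hu\|_u^2\le\|u-I_hu\|_u^2 .
\]
\end{thm}

\begin{thm}[Optimal order]\label{thm:optimal}
Let $\partial\Omega$ be smooth, and let $u\in C^\infty(\overline\Omega)$ with $D^2u$ positive definite on $\overline\Omega$. Assume that the meshes are shape-regular and quasi-uniform, and that all $\Omega_h$ contain a fixed disc. Then
\[
\|u-u_h\|_{L^2}+h\|\nabla(u-u_h)\|_{L^\infty}\lesssim h^2,\qquad\|u-u_h\|_{L^\infty}\lesssim h^2(1+|\log h|).
\]
\end{thm}

The assumptions on $u$ hold if $\Omega$ is smooth and uniformly convex, $g$ is smooth, and $\mu$ has a smooth positive density on $\overline\Omega$ \cite{CNS}.

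The remaining results use only the \emph{maximum angle condition}: all angles of the meshes are bounded away from $\pi$. It implies \cite{Krizek}
\begin{equation}\label{eq:interp}
\|\nabla(w-I_hw)\|_{L^p}\lesssim h\|D^2w\|_{L^p}\quad(1<p\le\infty),\qquad\|\nabla I_hw\|_{L^\infty}\lesssim\operatorname{Lip}w .
\end{equation}

\begin{thm}[Rate without regularity]\label{thm:rough}
Assume the maximum angle condition and $h\le1$. If $\mu\geq 0$ is any finite measure and $g$ is convex and Lipschitz, then $\|u-u_h\|_{L^\infty}\lesssim h^{1/32}$. If $u$ is $L$-Lipschitz, then $\|u-u_h\|_{L^\infty}\le CLh^{1/16}$, where $C$ depends only on $\Omega$ and the maximum angle.
\end{thm}

We do not expect the exponents in Theorem~\ref{thm:rough} to be sharp.

\subsection{Energy Estimate}
All three theorems rest on the following lemma. Its last estimate is modeled on an argument of B\l ocki for the complex equation \cite{Blocki}.

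\begin{lemma}[Error equation]\label{lem:err}
Let $U\in H^2(\Omega_h)$ be convex and let $\nu:=\det D^2U\dd x$. Let $w_h$ be the discrete solution with a measure $\sigma$ and boundary values $U$, and set $v:=w_h-I_hU\in S_h^0$. Then, for all $w\in S_h^0$,
\begin{equation}\label{eq:err}
\begin{split}
a_h(w_h+I_hU;v,w)&=2(v,w)_U+a_h(v;v,w)\\
&=(U-I_hU,w)_U+2\int w\dd(\nu-\sigma).
\end{split}
\end{equation}
Moreover, with $\psi$ as in Lemma~\ref{lem:ABP},
\begin{align}
\|v\|_U^2&\le(U-I_hU,v)_U+2\int v\dd(\nu-\sigma),\label{eq:err1}\\
\|v\|_{L^\infty}^2&\le R\big(\|v\|_U+\|U-I_hU\|_U\big)\|I_h\psi\|_U+R\Big|\int I_h\psi\dd(\nu-\sigma)\Big|.\label{eq:err2}
\end{align}
\end{lemma}

\begin{proof}
The first equality in \eqref{eq:err} follows from $w_h+I_hU=2I_hU+v$ and Lemma~\ref{lem:exact}. For the second, expand $w_h=I_hU+v$ and use \eqref{eq:sym} and Lemma~\ref{lem:exact}:
\[
-2\int w\dd\sigma=a_h(w_h;w_h,w)=(I_hU,w)_U+2(v,w)_U+a_h(v;v,w).
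\]
It remains to subtract \eqref{eq:weak}.

For $w=v$, the left-hand side of \eqref{eq:err} is $a_h(w_h;v,v)+\|v\|_U^2$, so Theorem~\ref{thm:pos} gives \eqref{eq:err1}. Lemma~\ref{lem:ABP} and \eqref{eq:sym} give $\|v\|^2_{L^\infty}\le-\frac R2a_h(v;v,I_h\psi)$. Taking $w=I_h\psi$ in \eqref{eq:err} then yields \eqref{eq:err2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Take $U=u$ and $\sigma=\nu=\mu$. Then \eqref{eq:err1} reads $(u-u_h,u_h-I_hu)_u\ge0$. Expanding $\|(u-u_h)+(u_h-I_hu)\|_u^2$ gives the claim.
\end{proof}

\begin{cor}[Solutions of limited regularity]\label{cor:rates}
Assume the maximum angle condition. If $u\in W^{2,3}(\Omega)$, then $\|u-u_h\|_u\lesssim h$ and $\|u-u_h\|_{L^\infty}\lesssim h^{1/2}$. If $u\in W^{2,\infty}(\Omega)$ and $\det D^2u\ge f_0>0$, then $\|\nabla(u-u_h)\|_{L^2}\lesssim h$.
\end{cor}

\begin{proof}
H\"older's inequality and \eqref{eq:interp} give $\|u-I_hu\|_u^2\lesssim h^2\|D^2u\|_{L^3}^3$ and $\|I_h\psi\|_u\lesssim1$. Apply Theorem~\ref{thm:energy} and \eqref{eq:err2}, and note that $u\in C^1(\overline\Omega)$. Under the last assumption, $\|\cdot\|_u$ is equivalent to $\|\nabla\cdot\|_{L^2}$.
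\end{proof}

\subsection{Optimal Order for Smooth Solutions}
In this subsection the assumptions of Theorem~\ref{thm:optimal} hold, and we set
\[
v:=u_h-I_hu,\qquad E:=u-I_hu,\qquad X(r):=\sup_{x\in\R^2}\frac{\|\nabla v\|_{L^2(B_r(x))}}{h\,r}.
\]
We have $|E|+h|\nabla E|\lesssim h^2$ on $\Omega_h$. Theorem~\ref{thm:energy} gives $X(R)\lesssim1$, and the definition gives $X(\varepsilon r)\le X(r)/\varepsilon$ for $0<\varepsilon\le1$.

The nonlinear term in \eqref{eq:err} is as large as the linear ones at the scale of the mesh, but small at larger scales. We therefore carry the bound on $X$ from $r=R$ down to $r\approx h$ by an induction on scales, in the spirit of \cite{AL}. It combines a duality estimate with a local energy estimate.

\begin{lemma}[Duality]\label{lem:dual}
Let $s\in C^\infty(\overline\Omega)$, and let $\zeta$ solve $-\dv(\cof D^2u\,\nabla\zeta)=s$ in $\Omega$ with $\zeta=0$ on $\partial\Omega$. Then
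\begin{equation}\label{eq:dual}
\Big|\int_\Omega s\,v\Big|\lesssim\int_\Omega\big(h^2+|\nabla v|^2\big)|D^2\zeta| .
\end{equation}
Furthermore, for $0<\rho\le R$,
\begin{equation}\label{eq:dipole}
\|\nabla(v*\eta_\rho)\|_{L^\infty(\R^2)}\lesssim\frac{h^2}\rho\big(1+X(\rho)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The boundary nodes lie on $\partial\Omega$, so $I_h\zeta\in S_h^0$. By \eqref{eq:swap} and Lemma~\ref{lem:exact}, $a_h(v;v,I_h\zeta)=(v,v)_\zeta$. Hence \eqref{eq:err} with $w=I_h\zeta$ gives
\[
2\int_\Omega sv=2(v,\zeta)_u=(2v-E,\zeta-I_h\zeta)_u+(E,\zeta)_u-(v,v)_\zeta .
\]
On each triangle $T$, $\nabla v$ is constant and $\|\nabla(\zeta-I_h\zeta)\|_{L^1(T)}\lesssim h\|D^2\zeta\|_{L^1(T)}$. Thus the first and third terms on the right are bounded as in \eqref{eq:dual}. Integration by parts in the second term gives
\[
|(E,\zeta)_u|\lesssim h^2\big(\|D^2\zeta\|_{L^1}+\|\nabla\zeta\|_{L^1(\partial\Omega_h)}\big)\lesssim h^2\|D^2\zeta\|_{L^1(\Omega)} .
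\]
In the last step we used the trace inequality, which is uniform for convex subsets of $\Omega$ containing a fixed disc, and Poincar\'e's inequality for $\nabla\zeta$, which has mean zero on $\Omega$. This proves \eqref{eq:dual}.

Now take $s=(\partial^\gamma\eta_\rho)(x-\cdot)$ with $x\in\R^2$ and $|\gamma|=m\in\{0,1\}$. We claim that
\begin{equation}\label{eq:green}
|D^2\zeta(y)|\lesssim(\rho+|x-y|)^{-2-m}\qquad\forall y\in\Omega .
\end{equation}
The operator is uniformly elliptic, and its coefficients and the domain are smooth. Its Green's function therefore satisfies $|\partial_x^\gamma\partial_y^{\gamma'}G(x,y)|\lesssim|x-y|^{-|\gamma|-|\gamma'|}$ for $1\le|\gamma|+|\gamma'|\le3$ \cite{Krasovskii}. For $|x-y|\ge2\rho$, \eqref{eq:green} follows from the representation formula. If $m=1$, we first move the derivative onto $G$, which vanishes on $\partial\Omega$. The representation formula also gives $|\nabla\zeta|\lesssim\rho^{-1-m}$ in all of $\Omega$. For $|x-y|\le2\rho$, the rescaled local Schauder estimates, in the interior or up to the boundary, then give
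\[
|D^2\zeta(y)|\lesssim\rho^{-1}\|\nabla\zeta\|_{L^\infty(\Omega)}+\|s\|_{L^\infty(\Omega)}+\rho\|\nabla s\|_{L^\infty(\Omega)}\lesssim\rho^{-2-m}.
\]

To obtain \eqref{eq:dipole}, insert \eqref{eq:green} with $m=1$ in \eqref{eq:dual} and sum over a grid of squares of side $\rho$. The integral of $|\nabla v|^2$ over each square is at most $h^2\rho^2X(\rho)^2$.
\end{proof}

\begin{lemma}[Local energy estimate]\label{lem:local}
Let $h\le r\le R$, $x\in\R^2$ and $B:=B_{4r}(x)$. Let $c$ be a constant, with $c=0$ unless $B\subset\Omega_h$. Then
\[
\|\nabla v\|_{L^2(B_r(x))}^2\lesssim h^2r^2+r^{-1}\big(1+X(r)\big)\|v-c\|_{L^4(B)}^2 .
\]
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ equal $1$ on $B_{2r}(x)$ and $0$ outside $B_{3r}(x)$, with $|\nabla\chi|\le1/r$. Set
\[
\hat v:=v-c,\qquad v_1:=I_h(\chi\hat v),\qquad v_2:=I_h(\chi^2\hat v).
\]
Then $v_1,v_2\in S_h^0$ vanish outside $B$, and $\nabla v_1=\nabla v$ on $B_r(x)$. Write $\delta_ew:=w(y)-w(z)$ for $e=[z,y]$. A direct expansion gives
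\[
(\delta_ev_1)^2=\delta_ev\,\delta_ev_2+\hat v(y)\hat v(z)(\delta_e\chi)^2 .
\]
Let $W:=u_h+I_hu$. By Theorem~\ref{thm:pos} and Lemma~\ref{lem:exact}, $a_h(W;v_1,v_1)\geq\|v_1\|_u^2$. By \eqref{eq:err}, $a_h(W;v,v_2)=(E,v_2)_u$. Therefore
\begin{equation}\label{eq:ims}
\|\nabla v_1\|_{L^2}^2\lesssim(E,v_2)_u+\sum_{e=[z,y]\in\Eh}\frac{j_e(W)}{|e|}\,\hat v(y)\hat v(z)(\delta_e\chi)^2 .
\end{equation}

Since $v_2=I_h(\chi v_1)$, shape regularity and Poincar\'e's inequality on $B$ give
\[
\|\nabla v_2\|_{L^2}\lesssim\|\nabla v_1\|_{L^2}+r^{-1}\|v_1\|_{L^2}\lesssim\|\nabla v_1\|_{L^2}.
\]
Hence $|(E,v_2)_u|\lesssim hr\|\nabla v_1\|_{L^2}$.

Next, $W=2I_hu+v$ and $|j_e(I_hu)|\lesssim h$, so $|j_e(W)|\lesssim h+\sum_{T\supset e}|\nabla v|_T|$. Only edges whose adjacent triangles lie in $B$ contribute to \eqref{eq:ims}, and $|\delta_e\chi|\le h/r$. By equivalence of norms on each triangle, the absolute value of the sum in \eqref{eq:ims} is bounded by a multiple of
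\[
r^{-2}\int_B\big(1+h^{-1}|\nabla v|\big)\hat v^2\lesssim r^{-1}\big(1+X(r)\big)\|\hat v\|_{L^4(B)}^2 .
\]
Young's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
{\em Step 1: An inequality for $X(r)$.} Let $h\le r\le R$ and $0<\varepsilon\le1$. Set $\rho:=\varepsilon r$, $\bar v:=v*\eta_\rho$ and $X:=X(r)$. Fix $x$ and let $B:=B_{4r}(x)$.

The function $|v-\bar v|$ is bounded by the convolution of $|\nabla v|$ with $C|y|^{-1}\mathbf 1_{B_\rho(0)}(y)$. This kernel has $L^{4/3}$ norm of order $\rho^{1/2}$, so
\[
\|v-\bar v\|_{L^4(B)}^2\lesssim\rho\,\|\nabla v\|_{L^2(B_{5r}(x))}^2\lesssim\varepsilon\,r^3h^2X^2 .
\]
If $B\subset\Omega_h$, take $c:=\bar v(x)$. Otherwise take $c:=0$; as $\Omega_h$ is convex, $\bar v$ then vanishes at some point of $B_{5r}(x)$. In both cases \eqref{eq:dipole} and $X(\rho)\le X/\varepsilon$ give
\[
\|\bar v-c\|_{L^\infty(B)}\lesssim r\|\nabla\bar v\|_{L^\infty(\R^2)}\lesssim\varepsilon^{-3}h^2(1+X^2).
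\]
We insert both bounds in Lemma~\ref{lem:local}, divide by $h^2r^2$, and take the supremum over $x$. This yields
\begin{equation}\label{eq:gap}
X^2\le C_*+C_*(1+X)\Big(\varepsilon X^2+\varepsilon^{-6}\frac{h^2}{r^2}(1+X^2)^2\Big),
\end{equation}
with $C_*$ independent of $h$, $r$ and $\varepsilon$.

\smallskip\noindent
{\em Step 2: Induction on scales.} Choose $X_0$ independent of $h$ with $X_0\ge X(R)$ and $X_0^2\ge C_*+1$. Then choose $\varepsilon$, and afterwards $K\ge1$, so that the second term on the right of \eqref{eq:gap} is at most $1$ whenever $X\le2X_0$ and $r\ge Kh$.

Let $r_k:=2^{-k}R$. If $X(r_k)\le X_0$ and $r_{k+1}\ge Kh$, then $X(r_{k+1})\le2X_0$, and \eqref{eq:gap} improves this to $X(r_{k+1})\le X_0$. The induction ends at a radius $r_k\in[h,2Kh)$ with $X(r_k)\le X_0$. Each triangle lies in a disc of this radius and has area comparable to $h^2$. Since $\nabla v$ is constant on it, we conclude that $\|\nabla v\|_{L^\infty}\lesssim h$.

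\smallskip\noindent
{\em Step 3: Conclusion.} Estimate \eqref{eq:dual} now reads $|\int_\Omega sv|\lesssim h^2\|D^2\zeta\|_{L^1(\Omega)}$. The bound $\|\zeta\|_{H^2(\Omega)}\lesssim\|s\|_{L^2(\Omega)}$ gives $\|v\|_{L^2}\lesssim h^2$. The choice $s=\eta_h(x-\cdot)$ and \eqref{eq:green} with $m=0$ give $|v*\eta_h|\lesssim h^2(1+|\log h|)$. Also $|v-v*\eta_h|\le h\|\nabla v\|_{L^\infty}\lesssim h^2$. The theorem follows from $u-u_h=E-v$.
\end{proof}

\subsection{Nonsmooth Solutions}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
In Steps 1--3 we assume that $u$ is $L$-Lipschitz, and constants depend only on $\Omega$ and the maximum angle. Extend $u$ to a convex $L$-Lipschitz function on $\R^2$. Set $\delta:=h^{1/2}$, $U:=u*\eta_\delta$ and $\nu:=\det D^2U\dd x$. Then $|U-u|\le L\delta$ and $|D^2U|\lesssim L/\delta$. The measures $\mu$ and $\nu$ have mass at most $\pi L^2$.

Let $\mathcal C$ be the set of smooth convex $L$-Lipschitz functions on $\R^2$, and set $[w]:=\sup_{W\in\mathcal C}\|w\|_W$. For $W\in\mathcal C$ and a bounded convex set $\omega$, we have $\int_\omega\Delta W\le L|\partial\omega|$. Hence $[w]\lesssim L^{1/2}\|\nabla w\|_{L^\infty}$. By \eqref{eq:interp}, for every $1$-Lipschitz $\psi$,
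\begin{equation}\label{eq:basic}
\|U-I_hU\|_U\lesssim L^{3/2}\delta,\qquad[I_h\psi]\lesssim L^{1/2}.
\end{equation}
Let $w_h$ and $U_h$ be the discrete solutions with boundary values $U$ and measures $\mu$ and $\nu$, respectively.

\smallskip\noindent
{\em Step 1: Change of boundary values.} Along $\partial\Omega_h$, the tangential derivative of a convex $L$-Lipschitz function is nondecreasing on each side. At a corner it drops by at most $L$ times the exterior angle. Its total variation is therefore at most $4\pi L$. Integration by parts on $\partial\Omega_h$ gives
\[
\|\partial_tI_h(u-U)\|_{L^2(\partial\Omega_h)}^2\le\|\partial_t(u-U)\|_{L^2(\partial\Omega_h)}^2\le8\pi L^2\delta .
\]
By \eqref{eq:stab}, $\|u_h-w_h\|_{L^\infty}\lesssim L\delta^{1/2}$.

\smallskip\noindent
{\em Step 2: Change of measure.} We claim that
\begin{equation}\label{eq:meas}
\Big|\int w\dd(\nu-\mu)\Big|\lesssim L^{3/2}\delta^{1/2}[w]\qquad\forall w\in S_h^0 .
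\end{equation}
For $\delta'<\delta$, set $U':=u*\eta_{\delta'}$, $\nu':=\det D^2U'\dd x$, $V:=U-U'$ and $W:=(U+U')/2\in\mathcal C$. Then $\nu-\nu'=\dv(\cof D^2W\,\nabla V)\dd x$, so $\int w\dd(\nu-\nu')=-(V,w)_W$. Fix $\chi\in C_0^\infty(\R^2)$ with $\chi\geq0$ and $\chi=1$ on $\Omega$. Since $|V|\le2L\delta$ and $|\nabla V|\le2L$,
\[
\|V\|_W^2\le-\int_{\R^2}\chi V\dd(\nu-\nu')-\int_{\R^2}V\cof D^2W\,\nabla V\cdot\nabla\chi\lesssim L^3\delta .
\]
The Cauchy--Schwarz inequality gives \eqref{eq:meas} with $\nu'$ in place of $\mu$. We then let $\delta'\to0$ and use (F3).

\smallskip\noindent
{\em Step 3: Comparison with $I_hU$.} For $W\in\mathcal C$, apply \eqref{eq:MTw} to $W-\max_{\overline{\Omega_h}}W$, which takes values in $[-LR,0]$ on $\overline{\Omega_h}$. Since $A_z(w_h-U_h)\le\mu_z+\nu_z$ by Theorem~\ref{thm:wp}, we obtain $[w_h-U_h]^2\lesssim L^3$. Moreover, Lemma~\ref{lem:err} with $\sigma=\nu$ and \eqref{eq:basic} give $\|U_h-I_hU\|_{L^\infty}\lesssim L\delta^{1/2}$.

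Let $v:=w_h-I_hU=(w_h-U_h)+(U_h-I_hU)$. We use \eqref{eq:meas} for the first summand and the bound on the masses for the second, and find
\[
\Big|\int v\dd(\nu-\mu)\Big|\lesssim L^3\delta^{1/2}.
\]
Now apply Lemma~\ref{lem:err} with $\sigma=\mu$. Estimates \eqref{eq:err1} and \eqref{eq:basic} give $\|v\|_U^2\lesssim L^3\delta^{1/2}$. Then \eqref{eq:err2}, \eqref{eq:basic} and \eqref{eq:meas} give $\|v\|_{L^\infty}^2\lesssim L^2\delta^{1/4}$. Together with Step 1 and $|u-I_hU|\le L(\delta+h)$, this proves
\[
\|u-u_h\|_{L^\infty}\lesssim L\delta^{1/8}=Lh^{1/16}.
\]

\smallskip\noindent
{\em Step 4: General data.} Let $u^\rho$ be as in Lemma~\ref{lem:trunc}, and let $u_h^\rho$ be the discrete solution with data $(\mu^\rho,g)$. By \eqref{eq:stab}, $\|u_h-u_h^\rho\|_{L^\infty}\lesssim\rho^{1/2}$. Lemma~\ref{lem:trunc} and Step 3 thus give
\[
\|u-u_h\|_{L^\infty}\lesssim\rho^{1/2}+\rho^{-1/2}h^{1/16},
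\]
and we choose $\rho=h^{1/16}$.
\end{proof}

\section{Solution of the Discrete Problem}\label{sec:iter}

As in the gradient flow of \cite{BGM}, we treat the nonlinear term explicitly, so that a single matrix serves for all steps. Given $u_h^n\in S_h$ with the prescribed boundary values, let $u_h^{n+1}$ have the same boundary values and satisfy
\begin{equation}\label{eq:iter}
\ell_z(u_h^{n+1})=\big(4\pi\mu_z+q_z(u_h^n)^2\big)^{1/2}\qquad\forall z\in\Nh .
\end{equation}
Here $q_z^2=\ell_z^2-4\pi A_z$ is evaluated from \eqref{eq:Az} and \eqref{eq:lz}. The iteration resembles the Poisson iteration of \cite{BFO}, with the mean value weights in place of the Laplacian. Our proof follows the use of the Miranda--Talenti inequality for equations with Cordes coefficients \cite{SS}.

\begin{prop}[Global convergence of the iteration]\label{prop:iter}
Set $\|v\|_*^2:=\sum_{z\in\Nh}\beta_z\ell_z(v)^2$, with $\beta_z$ as in \eqref{eq:MT}. On every triangulation, $\|\cdot\|_*$ is a norm on $S_h^0$, the iteration \eqref{eq:iter} is well defined, and \eqref{eq:scheme} has a unique solution $u_h$. There is $\kappa\in(0,1]$, independent of the data and of $u_h^0$, such that
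\[
\|u_h^{n+1}-u_h\|_*^2\le(1-\kappa)\|u_h^n-u_h\|_*^2\qquad\forall n\geq0 .
\]
On shape-regular meshes, $\kappa\gtrsim h_{\min}^2/R^2$, where $h_{\min}$ is the smallest diameter of a triangle.
\end{prop}

\begin{proof}
By \eqref{eq:lorentz} and \eqref{eq:MT}, every $v\in S_h^0$ satisfies
\begin{equation}\label{eq:contr}
\sum_{z\in\Nh}\beta_zq_z(v)^2+4\pi\|\nabla v\|_{L^2}^2\le\|v\|_*^2 .
\end{equation}
Thus $\|\cdot\|_*$ is a norm, and the square linear system \eqref{eq:iter} has a unique solution. Let $\Phi$ denote the map $u_h^n\mapsto u_h^{n+1}$, and let $\kappa\in(0,1]$ be the minimum of $4\pi\|\nabla v\|_{L^2}^2/\|v\|_*^2$ over $S_h^0\setminus\{0\}$.

The function $t\mapsto(4\pi\mu_z+t^2)^{1/2}$ is $1$-Lipschitz and $q_z$ is a seminorm. For $\phi_1,\phi_2$ with the prescribed boundary values, we therefore have $|\ell_z(\Phi\phi_1-\Phi\phi_2)|\le q_z(\phi_1-\phi_2)$. With \eqref{eq:contr}, this gives
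\[
\|\Phi\phi_1-\Phi\phi_2\|_*^2\le(1-\kappa)\|\phi_1-\phi_2\|_*^2 .
\]
By \eqref{eq:fixed}, the fixed points of $\Phi$ are the solutions of \eqref{eq:scheme}, and Banach's theorem applies. On shape-regular meshes, \eqref{eq:lz} gives $\|v\|_*^2\lesssim R^2h_{\min}^{-2}\|\nabla v\|_{L^2}^2$, which is the bound on $\kappa$.
\end{proof}

\section{An Explicit Example}\label{sec:example}

We close by showing why the results are compatible with the obstruction of \cite{CLM}. Divide the unit square into squares of side $\tau$, and cut each of them along the direction $(1,1)$. Let
\[
u=\tfrac12\big(ax_1^2+2bx_1x_2+cx_2^2\big),\qquad a,b,c>0,\quad ac>b^2 .
\]
The jumps $j_e(I_hu)$ across vertical, horizontal and diagonal edges are $(a+b)\tau$, $(c+b)\tau$ and $-\sqrt2\,b\tau$, respectively. By \eqref{eq:Az} and \eqref{eq:lz},
\[
A_z(I_hu)=(ac-b^2)\tau^2=\mu_z,\qquad\ell_z(I_hu)=2\tau\big(a+c+(2-\sqrt2)b\big)>0 .
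\]
Hence $u_h=I_hu$, and the method is exact at the nodes. However, $u_h$ is concave across every diagonal edge, for every $\tau$. The matrix of $a_h(u_h;\cdot,\cdot)$ has the positive off-diagonal entries $b$, so the scheme is not monotone. The discrete solutions are thus neither convex nor governed by an M-matrix, and Theorem~\ref{thm:pos} takes the place of both properties.

\end{document}
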